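\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\Dperf}{\mathrm{D}^{\mathrm{perf}}}
\newcommand{\Dqc}{\mathrm{D}_{\mathrm{qc}}}
\newcommand{\rN}{\mathrm{N}}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
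\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Noncommutative deformation equivalence of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complex surface with $p_g=0$ and $H_1=0$ which is not of general type has a blowup whose derived category is connected to that of a rational surface by smooth and proper families of categories. The same holds for the surfaces of general type constructed by Lee--Park and Park--Park--Shin. Thus, already for surfaces, noncommutative deformations preserve neither rationality, nor the Kodaira dimension, nor the fundamental group. These results follow from a general theorem: under the same conditions $p_g=0$ and $H_1=0$, smoothing a Wahl singularity and resolving it give the same noncommutative deformation class, up to blowups.
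\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a smooth compact complex surface. We say that $Y$ satisfies {\sf Severi's conditions} if
\begin{equation}\label{eq:severi}
p_g(Y)=0 \qquad\text{and}\qquad H_1(Y,\ZZ)=0.
\end{equation}
These conditions are invariant under deformations and blowups. They imply that $\Pic(Y)=H^2(Y,\ZZ)$ is a unimodular lattice containing a class of positive square, so $Y$ is projective. Severi asked whether they imply that $Y$ is rational. The answer is negative.

\begin{example}[\cite{Dol}]\label{ex:dolgachev}
Let $E(m_1,\dots,m_s)$ be a relatively minimal elliptic surface over $\PP^1$ with Euler number $12$ and multiple fibers of multiplicities $m_1,\dots,m_s$. If the $m_i$ are pairwise coprime, it satisfies~\eqref{eq:severi}, and for $s\ge2$ it has Kodaira dimension~$1$. The surface $E(2,3)$ is simply connected, while the fundamental group of $E(2,3,7)$ is an infinite triangle group.
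\end{example}

There are also simply connected examples of general type \cite{LP,PPS3,PPS4}. None of these surfaces, however often it is blown up, can be deformed to a rational one, since plurigenera are constant in families \cite{Iit}. Nor can it be derived equivalent to a rational one, since plurigenera are determined by the derived category \cite{Orl03}.

The second fact leads to the following problem. Do plurigenera, or at least rationality, of a surface depend only on the \emph{deformation class} of its derived category? We use the following precise formulation.

\begin{definition}\label{def:de}
A {\sf family of categories} is a $B$-linear category $\fC$, smooth and proper over a smooth connected affine curve $B$, see \cite[\S4]{Per}. {\sf Deformation equivalence} is the equivalence relation on smooth and proper categories generated by identifying any two closed fibers of a family.
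\end{definition}

\begin{remark}
Local considerations suggest a positive answer. If $p_g(Y)=0$ and $|-K_Y|=\varnothing$, then $\mathrm{HH}^2(Y)=H^1(Y,T_Y)$, so every first order deformation of $\Db(Y)$ comes from $Y$. Moreover, Hochschild homology has constant dimension in a family \cite{Mat}, so the numbers $p_g$ and $q$ of a surface are determined by the deformation class of its derived category.
\end{remark}

We show that the answer is negative in a strong sense: up to blowups and deformation equivalence of categories, Severi's question has a positive answer for all surfaces not of general type. We write $Y_k$ for any surface obtained from $Y$ by $k$ successive blowups of points.

\begin{theorem}\label{thm:intro}
Let $Y$ be a surface satisfying Severi's conditions. Assume that either
\begin{enumerate}
\item[(a)] $Y$ is not of general type, or
\item[(b)] $Y$ is a $\QQ$-Gorenstein smoothing of a projective rational surface $W$ with only Wahl singularities such that $H^2(W,T_W)=0$.
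\end{enumerate}
Then for all sufficiently large $k$ the category $\Db(Y_k)$ is deformation equivalent to the derived category of the blowup of $\PP^2$ at $k+9-K_Y^2$ points.
\end{theorem}

Part (b) applies to the simply connected surfaces of general type with $K^2=2,3,4$ from \cite{LP,PPS3,PPS4}. Both parts are deduced from Theorem~\ref{thm:main}, which compares the minimal resolution $X$ of a surface $W$ with one Wahl singularity to a $\QQ$-Gorenstein smoothing $S$ of $W$.

The comparison takes three steps. First, by results of Karmazyn--Kuznetsov--Shinder \cite{KKS}, Kawamata \cite{Kaw21}, and Tevelev--Urz\'ua \cite{TU}, there are semiorthogonal decompositions
\begin{equation*}
\Db(X)=\langle L_0,\dots,L_r,\cB_o\rangle
\qquad\text{and}\qquad
\Db(S)=\langle H,\cB_t\rangle,
\end{equation*}
where the $L_i$ are line bundles and $H$ is Hacking's exceptional bundle \cite{Hac13}. Although $W$ is singular, the components $\cB_o$ and $\cB_t$ are fibers of a smooth and proper family. We verify this by Kuznetsov's fiberwise method \cite[\S2.2]{Kuz22}.

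Second, we show that the way in which exceptional objects are attached to such a component is determined, up to deformation, by their ranks and anticanonical degrees (Proposition~\ref{prop:words}). This turns the rest of the problem into a question about sequences of vectors in $\ZZ^2$ modulo mutations.

The sequence given by the $L_i$ is in general not equivalent to the one given by $H$ and $r$ exceptional curves (Example~\ref{ex:four}). In the third step we prove that they become equivalent in the presence of one more line bundle of large degree and of many exceptional curves (Proposition~\ref{prop:hurwitz}). We then create these additional objects by blowing up general points.

Theorem~\ref{thm:intro} has the following consequence.

\begin{corollary}\label{cor:intro}
There are four smooth projective surfaces with deformation equivalent derived categories such that
\begin{itemize}
\item the first is rational,
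\item the second is simply connected of Kodaira dimension $1$,
\item the third is simply connected of general type,
\item the fourth has infinite fundamental group.
\end{itemize}
\end{corollary}

The closest earlier results we know concern semiorthogonal components. Besides the works mentioned above, Kuznetsov and Shinder \cite{KS} used singular degenerations to connect components of derived categories of Fano threefolds of different types. Cho and Lee \cite{CL} used Wahl degenerations to find exceptional collections and phantoms on $E(2,3)$. Here, in contrast, the entire derived categories are connected.

Theorem~\ref{thm:intro} does not cover all surfaces of general type satisfying~\eqref{eq:severi}, because our method needs a degeneration. We also do not determine how many blowups are necessary.

\medskip

{\bf Conventions.}
We work over $\CC$. Triangulated categories are DG-enhanced and idempotent complete, and functors between them are derived. In a semiorthogonal decomposition $\langle\cA,\cB\rangle$ there are no morphisms from $\cB$ to $\cA$. We write $\chi(-,-)$ for the Euler form.

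\section{Framed categories}

\subsection{Attaching an exceptional object}

Let $\fC$ be a family of categories over $B$ and let $\cG\in\fC$. We denote by
\begin{equation*}
\fC[\cG]=\langle E\otimes\Dperf(B),\fC\rangle
\end{equation*}
the gluing of $\Dperf(B)$ and $\fC$ in which $\RHom(E,-)\vert_{\fC}=\RHom(\cG,-)$. This is again a family of categories. Indeed, properness is clear. The diagonal bimodule of a gluing is the cone of a morphism from the bimodule induced by the gluing module to the sum of the bimodules induced by the two diagonals, and all three are perfect (cf.\ \cite[\S3]{Orl16}).

The same construction makes sense over a point, and the fiber of $\fC[\cG]$ over $t\in B$ is $\fC_t[\cG_t]$. Conversely, a smooth and proper category $\langle E,\cC\rangle$ with $E$ exceptional is equivalent to $\cC[G]$, where $G\in\cC$ corepresents the functor $\RHom(E,-)\vert_\cC$.

Let $\cC$ be smooth and proper. Consider the equivalence relation $\equiv$ on its objects generated by identifying any two closed fibers of an object of $\cC\otimes\Dperf(B)$, where $B$ is a smooth connected affine curve. Let $\rN(\cC)$ be the set of equivalence classes.

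\begin{lemma}\label{lemma:n}
Direct sum makes $\rN(\cC)$ a quotient group of $\mathrm{K}_0(\cC)$. The Euler form descends to $\rN(\cC)$, and $\rN(\langle\cA,\cB\rangle)=\rN(\cA)\oplus\rN(\cB)$.
\end{lemma}

\begin{proof}
Adding a constant object to a family shows that $\rN(\cC)$ is a commutative monoid. Given a triangle $G'\to G\to G''\xrightarrow{\delta}G'[1]$, the object $\Cone(t\delta)[-1]$ over the affine line has fibers $G$ and $G'\oplus G''$ at $t=1$ and $t=0$. Hence $G\equiv G'\oplus G''$. In particular $G\oplus G[1]\equiv0$, and the first claim follows. The second claim holds because Euler characteristics are constant in families. The last holds because the projection functors extend to $\cC\otimes\Dperf(B)$.
\end{proof}

\subsection{Framings and words}

We endow $\ZZ^2$ with the form $\omega((r,d),(r',d'))=rd'-r'd$ and denote by
\begin{equation*}
\tau_u(v)=v-\omega(u,v)\,u
\end{equation*}
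the transvection associated with $u\in\ZZ^2$. It determines $u$ up to sign. The linear algebra below is familiar from the theory of surface-like lattices, see \cite{Kuz17,HT}.

\begin{definition}\label{def:framed}
A {\sf framed category} is a smooth and proper category $\cC$ such that $\rN(\cC)$ is free of finite rank and $\chi$ is unimodular on it, together with a homomorphism $\nu\colon\rN(\cC)\to\ZZ^2$ satisfying
\begin{equation}\label{eq:framing}
\chi(x,y)-\chi(y,x)=\omega(\nu(x),\nu(y)).
\end{equation}
Two framed categories are {\sf linked} if they are fibers $\fC_o$, $\fC_t$ of a family containing objects $\cF_1,\dots,\cF_n$ which restrict to bases of both $\rN(\fC_o)$ and $\rN(\fC_t)$ and satisfy $\nu(\cF_{i,o})=\nu(\cF_{i,t})$. We write $\approx$ for the equivalence relation generated by links.
\end{definition}

Of course, $\cC\approx\cC'$ implies that $\cC$ and $\cC'$ are deformation equivalent. A semiorthogonal component of a framed category is framed by the restriction of $\nu$.

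\begin{remark}\label{rem:basis}
If $\rN(\fC_o)$ and $\rN(\fC_t)$ have the same rank, it is enough to check that the $\cF_i$ restrict to a basis of $\rN(\fC_o)$. Indeed, their restrictions to $\fC_t$ have the same unimodular Gram matrix, so they form a basis too.
\end{remark}

A {\sf word} is a finite sequence $w=(v_1,\dots,v_m)$ of vectors in $\ZZ^2$; inside a word, $v^k$ stands for $k$ copies of $v$. {\sf Hurwitz equivalence} of words, denoted by $\sim$, is generated by sign changes of entries and by the moves
\begin{equation*}
(u,v)\sim(\tau_u(v),u)\qquad\text{and}\qquad(u,v)\sim(v,\tau_v^{-1}(u))
\end{equation*}
on adjacent entries. It preserves the product $\tau_w=\tau_{v_1}\cdots\tau_{v_m}$. Iterating the second move gives
\begin{equation}\label{eq:pass}
(u,w)\sim(w,\tau_w^{-1}(u))\qquad\text{and}\qquad(w,u)\sim(u,\tau_u^{-1}(w)),
\end{equation}
where $\tau_u^{-1}$ is applied to each entry of $w$.

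\begin{proposition}\label{prop:words}
For any framed category $\cC$ and any word $w=(v_1,\dots,v_m)$ there is a framed category
\begin{equation*}
w*\cC=\langle E_1,\dots,E_m,\cC\rangle
\end{equation*}
whose framing extends that of $\cC$, where the $E_i$ are exceptional and $\nu(E_i)=v_i$. Up to $\approx$, a category with these properties depends only on the Hurwitz class of $w$ and the $\approx$-class of $\cC$.
\end{proposition}

\begin{proof}
First let $w=(v)$. By~\eqref{eq:framing}, setting $\nu(E)=v$ defines a framing of $\cC[G]$ exactly when
\begin{equation}\label{eq:g}
\chi(G,y)=\omega(v,\nu(y))\qquad\text{for all }y\in\rN(\cC).
\end{equation}
By unimodularity, there is a unique class $[G]\in\rN(\cC)$ with this property. This proves existence. Any two objects in this class are joined by a chain of objects $\cG\in\cC\otimes\Dperf(B)$. Each family $(\cC\otimes\Dperf(B))[\cG]$, with $E$ and constant objects representing a basis of $\rN(\cC)$, is a link. Hence $v*\cC$ is unique up to $\approx$.

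Now let $\fC_o$ and $\fC_t$ be linked by objects $\cF_i\in\fC$. Choose a direct sum $\cG$ of shifts of the $\cF_i$ such that $\cG_o$ satisfies~\eqref{eq:g}. Evaluating on $y=\cF_{i,t}$ shows that $\cG_t$ satisfies~\eqref{eq:g} as well. Thus $\fC[\cG]$, with the objects $E$ and $\cF_i$, links $v*\fC_o$ and $v*\fC_t$.

By induction on $m$, the category $w*\cC$ exists, and for fixed $w$ its class depends only on the class of $\cC$. Finally, \eqref{eq:framing} gives $\chi(E_i,E_{i+1})=\omega(v_i,v_{i+1})$. So mutations and shifts of the collection $E_1,\dots,E_m$ act on $w$ by Hurwitz moves and sign changes. They change neither the ambient category nor $\cC$.
\end{proof}

Let $\cC$ be framed. For $v\in\ZZ^2$ let $x_v\in\rN(\cC)$ be the class such that $\chi(y,x_v)=\omega(\nu(y),v)$ for all $y$. We define the {\sf monodromy} of $\cC$ by
\begin{equation*}
\tau_\cC(v)=v-\nu(x_v).
\end{equation*}
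It is invariant under $\approx$, and equals $\tau_{\nu(E)}$ if $\cC$ is generated by an exceptional object $E$.

\begin{lemma}\label{lemma:monodromy}
If $\cC=\langle\cA,\cB\rangle$, then $\tau_\cC=\tau_\cA\circ\tau_\cB$.
\end{lemma}

\begin{proof}
Write $x_v=x'+x''$ with $x'\in\rN(\cA)$ and $x''\in\rN(\cB)$. For $y\in\rN(\cB)$ we have $\chi(y,x'')=\omega(\nu(y),v)$, hence $\tau_\cB(v)=v-\nu(x'')$. For $y\in\rN(\cA)$ we have $\chi(y,x'')=\omega(\nu(y),\nu(x''))$ by~\eqref{eq:framing}, hence $\chi(y,x')=\omega(\nu(y),\tau_\cB(v))$. Therefore $\tau_\cA(\tau_\cB(v))=v-\nu(x'')-\nu(x')$.
\end{proof}

\subsection{The framing of a surface}

From now on we use the notation
\begin{equation*}
b=(0,1)\qquad\text{and}\qquad[d]=(1,d),\qquad\text{so that}\qquad\tau_b([d])=[d+1].
\end{equation*}

\begin{lemma}\label{lemma:surface}
Let $Y$ satisfy~\eqref{eq:severi}. Then $(\rk,c_1,\chi)$ identifies $\rN(\Db(Y))$ with $\ZZ\oplus H^2(Y,\ZZ)\oplus\ZZ$, and
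\begin{equation*}
\nu(F)=(\rk(F),-K_Y\cdot c_1(F))
\end{equation*}
makes $\Db(Y)$ a framed category with monodromy $\tau_b^{-K_Y^2}$. Moreover, $\Db(Y_k)=b^k*\Db(Y)$.
\end{lemma}

\begin{proof}
The kernel of $(\rk,\det)\colon\mathrm{K}_0(Y)\to\ZZ\oplus\Pic(Y)$ is generated by structure sheaves of points, and these all have the same class in $\rN(\Db(Y))$. This gives the first claim. With respect to the filtration by codimension of support, the Euler form is block anti-triangular with blocks $1$, minus the intersection form, and $1$. So it is unimodular. Identity~\eqref{eq:framing} follows from Riemann--Roch.

The class $x_b$ is that of a point, so the monodromy fixes $b$. By Serre duality $x_{[0]}$ is the difference of the classes of $\cO_Y$ and $\cO_Y(K_Y)$, so the monodromy takes $[0]$ to $[-K_Y^2]$.

Finally, if $E\subset Y_1$ is the exceptional curve, then $\Db(Y_1)=\langle\cO_E(-1),\Db(Y)\rangle$ by \cite{Orl92}. Here $\nu(\cO_E(-1))=b$, and pullback preserves $\nu$.
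\end{proof}

We call two surfaces $Y$, $Y'$ satisfying~\eqref{eq:severi} {\sf stably equivalent} if $\Db(Y_k)\approx\Db(Y'_{k'})$ for some $k$, $k'$. By Proposition~\ref{prop:words} and Lemma~\ref{lemma:surface} this does not depend on the centers of the blowups, and it persists when $k$ and $k'$ are increased by the same amount. So stable equivalence is an equivalence relation.

\begin{lemma}\label{lemma:classical}
Surfaces satisfying~\eqref{eq:severi} are stably equivalent if they are birational, or if they are deformation equivalent as complex manifolds.
\end{lemma}

\begin{proof}
Birational surfaces have a common blowup. In a smooth proper holomorphic family of surfaces satisfying~\eqref{eq:severi}, an ample line bundle on a fiber extends to its neighborhood because $H^2(\cO)=0$. Thus the family is locally induced from a Hilbert scheme, and it suffices to consider a smooth projective family over a connected smooth algebraic curve.

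Over a connected \'etale neighborhood of any point $o$, the family has a section and all line bundles on the fiber over $o$ extend. The line bundles and the structure sheaf of the section provide objects that restrict to a basis of the group $\rN$ of this fiber. The values of $\nu$ on them are constant. By Remark~\ref{rem:basis}, all fibers over a Zariski neighborhood of $o$ are linked to the fiber over $o$. Any two such neighborhoods meet.
\end{proof}

\section{Wahl degenerations}

In \S\ref{ss:common} we construct the common part of the derived categories of a smoothing and of a resolution. In \S\ref{ss:words} we compare the words describing the remaining parts. These results are combined in \S\ref{ss:main}.

\subsection{The common component}\label{ss:common}

A {\sf Wahl singularity} is a cyclic quotient singularity $\frac1{n^2}(1,na-1)$, where $0<a<n$ are coprime. Its link has first homology $\ZZ/n^2$. The Milnor fiber of its $\QQ$-Gorenstein smoothing is a rational homology ball with first homology $\ZZ/n$, and every smoothing with Milnor number zero is $\QQ$-Gorenstein; see \cite{Wah}, \cite[\S3]{KSB}, and \cite{Hac13}.

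By a {\sf Wahl degeneration} we mean a proper flat holomorphic family over a disc with $\QQ$-Gorenstein total space, whose only singular fiber is the central one, $W$, and such that $W$ has exactly one singular point, which is a Wahl singularity. We denote a smooth fiber by $S$ and the minimal resolution of $W$ by
\begin{equation*}
\pi\colon X\to W.
\end{equation*}
The exceptional locus of $\pi$ is a chain of smooth rational curves $C_1,\dots,C_r$. We put $e_i=-C_i^2$ and call $(e_1,\dots,e_r)$ a {\sf Wahl chain}.

\begin{lemma}[cf.\ \cite{Hac13}]\label{lemma:topology}
If $S$ satisfies~\eqref{eq:severi}, then so does $X$, and
\begin{equation}\label{eq:numbers}
b_2(X)=b_2(S)+r,\qquad K_X^2=K_S^2-r.
\end{equation}
Moreover, $W$ is projective, $H^1(W,\cO_W)=H^2(W,\cO_W)=0$, and the local class group of the singular point is generated by a Weil divisor on $W$.
\end{lemma}

\begin{proof}
Let $W^\circ$ be the complement in $W$ of an open conical neighborhood of the singular point. By Mayer--Vietoris and the vanishing of $H_1(S,\ZZ)$, the group $H_1(W^\circ,\ZZ)\oplus\ZZ/n$ is a quotient of $\ZZ/n^2$. So the order of $H_1(W^\circ,\ZZ)$ divides $n^2$ and is coprime to $n$. Hence this group vanishes, and so does its quotient $H_1(X,\ZZ)$.

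The singularity is rational, so $H^i(X,\cO_X)=H^i(W,\cO_W)$ and $\chi(\cO_X)=\chi(\cO_S)=1$. Thus $p_g(X)=0$. In particular $X$ is projective, and then so is $W$ by \cite{Art}. The Milnor number is zero, so the Euler numbers of $X$ and $S$ differ by $r$. Together with Noether's formula this gives~\eqref{eq:numbers}.

Finally, consider the maps
\begin{equation*}
\Pic(X)=H^2(X,\ZZ)\to H^2(W^\circ,\ZZ)\to H^2(\partial W^\circ,\ZZ).
\end{equation*}
By duality their cokernels embed into $H_1(\bigcup C_i,\ZZ)=0$ and $H_1(W^\circ,\ZZ)=0$, respectively. The last term is the local class group.
\end{proof}

In the rest of this section we assume that $S$ satisfies~\eqref{eq:severi}. Since we are interested in $S$ only up to stable equivalence, we may also assume that the degeneration is algebraic. Indeed, as $H^2(W,\cO_W)=0$, an ample bundle on $W$ extends, and the family is induced by a map from a smaller disc to an irreducible component of a Hilbert scheme. Take a smooth connected algebraic curve mapping to this component and passing through the point $[W]$ and a point representing a smooth fiber of the original family. Its smooth fibers are deformation equivalent to $S$, so Lemma~\ref{lemma:classical} applies. They have the same Euler number as $W$, so the new smoothing has Milnor number zero and is $\QQ$-Gorenstein.

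We thus have a projective $\QQ$-Gorenstein smoothing $\cW\to B$ of $W=\cW_o$ over a smooth pointed affine curve $(B,o)$, with $S=\cW_t$ for some $t\ne o$. We will replace $B$ by \'etale neighborhoods of $o$ whenever convenient. In particular, we assume that all line bundles on $W$ extend to $\cW$, and that there is a section passing through a smooth point $p\in W$.

The following result applies by Lemma~\ref{lemma:topology}.

\begin{theorem}[{\cite[\S\S2--3]{KKS}, \cite{Kaw21}, \cite[Theorem~1.16]{TU}}]\label{thm:known}
There are line bundles $L_0,\dots,L_r$ on $X$ with $L_i=L_{i-1}(C_i)$ and $L_i\cdot C_i=-1$ for $1\le i\le r$, which have the following properties.
\begin{enumerate}
\item[(i)] They form an exceptional collection, and all $\pi_*L_i$ are isomorphic to the same torsion free sheaf $R$ of rank one. The category $\cB_o={}^\perp R\subset\Db(W)$ is contained in $\Dperf(W)$, and there are semiorthogonal decompositions
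\begin{equation*}
\Db(W)=\langle\cA_o,\cB_o\rangle,\qquad\Db(X)=\langle L_0,\dots,L_r,\pi^*\cB_o\rangle,
\end{equation*}
where $\cA_o$ is generated by $R$.
\item[(ii)] After shrinking $B$, there is a $B$-linear semiorthogonal decomposition $\Db(\cW)=\langle\fA,\fB\rangle$ with $\fB\subset\Dperf(\cW)$. It is compatible, under restriction to fibers, with the above decomposition of $\Db(W)$ and with a decomposition $\Db(S)=\langle H,\cB_t\rangle$, where $H$ is an exceptional vector bundle.
\end{enumerate}
\end{theorem}

The functor $\pi^*$ is fully faithful on $\Dperf(W)$. We regard $\cB_o$ and $\cB_t$ as framed categories by means of their embeddings into $\Db(X)$ and $\Db(S)$.

\begin{proposition}\label{prop:common}
After shrinking $B$, the category $\fB$ is a family of categories which links $\cB_o$ and $\cB_t$.
\end{proposition}

\begin{proof}
Let $\pr\colon\Db(\cW)\to\fB$ be the right adjoint of the inclusion, and let $\cO(1)$ be a relatively very ample bundle on $\cW$. The fiber $\fB_o$ is the thick subcategory of $\Dperf(W)$ generated by restrictions of objects of $\fB$, so it is contained in $\cB_o$. It contains the projections to $\cB_o$ of all $\cO_W(i)$, and these line bundles generate $\Dperf(W)$. Hence $\fB_o=\cB_o$. Similarly $\fB_t=\cB_t$.

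The category $\fB$ is proper over $B$ because $\Dperf(\cW)$ is. For smoothness we follow the proof of \cite[Theorem~2.10]{Kuz22}. The fully faithful functor
\begin{equation*}
\fB\otimes_B\fB^{\mathrm{op}}\to\Dperf(\cW\times_B\cW),\qquad(F,G)\mapsto F\boxtimes G^\vee,
\end{equation*}
extends to a fully faithful functor from $\fB$-bimodules to $\Dqc(\cW\times_B\cW)$. Let $\Delta$ be the image of the diagonal bimodule. Then $\fB$ is smooth over $B$ if and only if $\Delta$ is perfect. For $F,G\in\Dperf(\cW)$ we have
\begin{equation*}
\RHom(F\boxtimes G^\vee,\Delta)\cong\RHom(F,\pr(G))\in\Dperf(B).
\end{equation*}
Taking $F=\cO(i)$, $G=\cO(j)$ and using Beilinson's decomposition, we see that the pushforward of $\Delta$ to $\PP^N\times\PP^N\times B$ is bounded and coherent. Hence so is $\Delta$.

The restriction of $\Delta$ to $W\times W$ is the image of the diagonal bimodule of $\cB_o$. It is perfect, because $\cB_o$ is a component of $\Db(X)$ and therefore smooth. By \cite[Corollary~2.12]{Kuz22}, a bounded coherent complex on a proper $B$-scheme whose restriction to the fiber over $o$ is perfect is itself perfect over a neighborhood of $o$. So $\fB$ is smooth after shrinking $B$.

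It remains to lift a basis. Let $F\in\cB_o$. By Lemma~\ref{lemma:surface} the class of $\pi^*F$ in $\rN(\Db(X))$ is an integral combination of the pullbacks of $\cO_W$, $\det(F)$, and $\cO_p$. These three objects extend to perfect complexes on $\cW$. So there is $\cG\in\Dperf(\cW)$ such that $\pi^*\cG_o$ and $\pi^*F$ have the same class. Put $\cF=\pr(\cG)$. For every $F'\in\cB_o$ we have
\begin{equation*}
\chi(F',\cF_o)=\chi(F',\cG_o)=\chi(F',F),
\end{equation*}
so $\cF_o$ and $F$ have the same class in $\rN(\cB_o)$. Furthermore, $\rk(\cF_o)=\rk(\cF_t)$, and since $K_\cW$ is $\QQ$-Cartier,
\begin{equation*}
K_X\cdot\pi^*\det(\cF_o)=K_W\cdot\det(\cF_o)=K_S\cdot\det(\cF_t).
\end{equation*}
Thus $\nu(\cF_o)=\nu(\cF_t)$. By~\eqref{eq:numbers}, both $\rN(\cB_o)$ and $\rN(\cB_t)$ have rank $b_2(S)+1$, so Remark~\ref{rem:basis} completes the proof.
\end{proof}

\subsection{The word of a Wahl chain}\label{ss:words}

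We say that a word $\ell=([d_0],\dots,[d_r])$ {\sf belongs to} a chain $(e_1,\dots,e_r)$ if
\begin{equation*}
d_i-d_{i-1}=2-e_i\qquad\text{for }1\le i\le r.
\end{equation*}
By adjunction, this holds for the word $(\nu(L_0),\dots,\nu(L_r))$.

Recall from \cite[Proposition~3.11]{KSB} that the Wahl chains are obtained from $(4)$ by iterating the operations
\begin{equation*}
\alpha(e_1,\dots,e_r)=(e_1+1,e_2,\dots,e_r,2),\qquad
\beta(e_1,\dots,e_r)=(2,e_1,\dots,e_{r-1},e_r+1).
\end{equation*}
It follows that $\sum(e_i-2)=r+1$. So a word belonging to a Wahl chain satisfies
\begin{equation}\label{eq:drop}
d_r+1=d_0-r.
\end{equation}
We will repeatedly use the relations
\begin{equation}\label{eq:basic}
([d],[d+1])\sim(b,[d])\sim([d+1],b),
\end{equation}
each of which is a single Hurwitz move. The induction in the next proof is a numerical counterpart of the flips studied in \cite{HTU}.

\begin{proposition}\label{prop:hurwitz}
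Let $\ell=([d_0],\dots,[d_r])$ belong to a Wahl chain, or let $r=0$. There is a vector $h\in\ZZ^2$ such that for every $d\ge d_r+2$ and all $j$ sufficiently large with respect to $d$,
\begin{equation}\label{eq:hurwitz}
(\ell,[d],b^j)\sim(b^r,h,[d],b^j).
\end{equation}
\end{proposition}

\begin{proof}
We use induction on $r$. For $r=0$ take $h=[d_0]$. Let $r\ge1$ and put $m=d_r+1$.

\emph{Step 1: normalizing the tail.} For any integer $x$ and any word $w$, relations~\eqref{eq:basic} and~\eqref{eq:pass} give
\begin{equation*}
([x],b^j,w)\sim([x-1],[x],b^{j-1},w)\sim([x-1],b^{j-1},w')
\end{equation*}
for some word $w'$. Apply both equivalences $d-m-1$ times, and then the first one once more. We obtain
\begin{equation*}
([d],b^j)\sim([m],[m+1],b^{k},w''),\qquad k=j-(d-m),
\end{equation*}
for some word $w''$. So it suffices to find $h$ such that for all large $k$
\begin{equation}\label{eq:reduced}
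(\ell,[m],[m+1],b^k)\sim(b^r,h,[m],[m+1],b^k).
\end{equation}

\emph{Step 2: shortening the chain.} Let $i$ be the largest index with $e_i\ge3$, and put $s=r-i+1$. The last $s$ entries of $\ell$ are equal to $[m-1]$. Applying $([m-1],[m])\sim([m],b)$ a total of $s$ times, we get
\begin{equation}\label{eq:contract}
(\ell,[m])\sim([d_0],\ell^+,b^s),\qquad\text{where}\quad\ell^+=([d_1],\dots,[d_{i-1}],[m]).
\end{equation}
If our chain is $\alpha^{r-1}(4)$, then $i=1$ and $\ell^+=([m])$. Otherwise it has the form
\begin{equation*}
\alpha^{s-1}\beta(c_1,\dots,c_{i-1})=(s+1,c_1,\dots,c_{i-2},c_{i-1}+1,\underbrace{2,\dots,2}_{s-1})
\end{equation*}
for a Wahl chain $(c_1,\dots,c_{i-1})$. Since $m=d_i+1$, the word $\ell^+$ belongs to this shorter chain. In both cases the induction hypothesis applies to $\ell^+$; let $h^+$ be the vector it provides.

\emph{Step 3: applying the induction hypothesis.} The last entry of $\ell^+$ is $[m]$, and $m+1+s\ge m+2$. So for large $k$ we have
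\begin{align*}
(\ell,[m],[m+1],b^k)
&\sim([d_0],\ell^+,b^s,[m+1],b^k)&&\text{by~\eqref{eq:contract}}\\
&\sim([d_0],\ell^+,[m+1+s],b^{s+k})&&\text{by~\eqref{eq:basic}}\\
&\sim([d_0],b^{i-1},h^+,[m+1+s],b^{s+k})&&\text{by induction}\\
&\sim([d_0],b^{i-1},h^+,b^s,[m+1],b^k)&&\text{by~\eqref{eq:basic}}\\
&\sim(b^r,[d_0-r],\tau_b^{-s}(h^+),[m+1],b^k)&&\text{by~\eqref{eq:pass}.}
\end{align*}
By~\eqref{eq:drop} we have $d_0-r=m$. One more Hurwitz move gives~\eqref{eq:reduced} with $h=\tau_{[m]}\tau_b^{-s}(h^+)$.
\end{proof}

\begin{example}\label{ex:four}
For the chain $(4)$ and $\ell=([0],[-2])$ the proof gives $h=(2,-3)$. The words $\ell$ and $(b,h)$ generate different subgroups of $\ZZ^2$, so they are not Hurwitz equivalent. Thus the tail $([d],b^j)$ cannot be cancelled from~\eqref{eq:hurwitz}.
\end{example}

\subsection{The main result}\label{ss:main}

We now realize the tail of~\eqref{eq:hurwitz} on a blowup of $X$. We keep the notation $L_i$ for the pullbacks of these line bundles.

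\begin{lemma}\label{lemma:tail}
There are arbitrarily large integers $d$ with the following property. For every $j\ge0$ some blowup $X_N$ of $X$ carries an exceptional collection
\begin{equation*}
(L_0,\dots,L_r,M,P_1,\dots,P_j)
\end{equation*}
with $\nu(M)=[d]$ and $\nu(P_1)=\dots=\nu(P_j)=b$.
\end{lemma}

\begin{proof}
Let $A$ be an ample line bundle on $W$ with $H^{>0}(W,R\otimes A)=0$, and put $k=h^0(W,R\otimes A)$. The sheaf $R$ is torsion free, and it is invertible on the smooth locus of $W$. Choosing points one at a time, we find a set $Z$ of $k$ smooth points for which the evaluation map $H^0(W,R\otimes A)\to(R\otimes A)\vert_Z$ is an isomorphism.

Let $X_k$ be the blowup of $X$ at $Z$, let $D$ be the sum of its exceptional curves, and let $M=A^{-1}(D)$, where we omit the pullback from the notation. By the projection formula and Theorem~\ref{thm:known}(i),
\begin{equation*}
\Ext^\bullet(M,L_i)=H^\bullet(X_k,L_i\otimes A(-D))=H^\bullet(W,R\otimes A\otimes I_Z)=0.
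\end{equation*}
Line bundles on $X_k$ are exceptional, so $(L_0,\dots,L_r,M)$ is an exceptional collection. We have $\nu(M)=[d]$ with $d=K_W\cdot A+k$. When $A$ is replaced by its powers, the first summand grows linearly and the second quadratically. So $d$ can be made arbitrarily large.

Finally, blow up $j$ more distinct points, and let $P_1,\dots,P_j$ be the structure sheaves of the new exceptional curves. Then $\Db(X_{k+j})=\langle\Db(X_k),P_1,\dots,P_j\rangle$ by \cite{Orl92}, and $\nu(P_i)=b$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $S$ be a smooth fiber of a Wahl degeneration, and let $X$ be the minimal resolution of the central fiber. If $S$ satisfies Severi's conditions, then so does $X$, and $S$ and $X$ are stably equivalent.
\end{theorem}

\begin{proof}
The first claim is part of Lemma~\ref{lemma:topology}. For the second we make the reductions of \S\ref{ss:common}. Let $\ell=(\nu(L_0),\dots,\nu(L_r))$. By Theorem~\ref{thm:known} and Proposition~\ref{prop:common},
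\begin{equation*}
\Db(X)=\ell*\cB_o,\qquad\Db(S)=\nu(H)*\cB_t,\qquad\cB_o\approx\cB_t.
\end{equation*}

Let $h$ be the vector from Proposition~\ref{prop:hurwitz}. Taking products of transvections in~\eqref{eq:hurwitz} gives
\begin{equation}\label{eq:product}
\tau_\ell=\tau_b^r\circ\tau_h.
\end{equation}
On the other hand, Lemmas~\ref{lemma:monodromy} and~\ref{lemma:surface} give
\begin{equation*}
\tau_\ell\circ\tau_{\cB_o}=\tau_b^{-K_X^2}\qquad\text{and}\qquad\tau_{\nu(H)}\circ\tau_{\cB_t}=\tau_b^{-K_S^2}.
\end{equation*}
Since $\tau_{\cB_o}=\tau_{\cB_t}$ and $K_S^2=K_X^2+r$, we obtain $\tau_\ell=\tau_b^r\circ\tau_{\nu(H)}$. Hence $\nu(H)=\pm h$, and Proposition~\ref{prop:words} gives
\begin{equation}\label{eq:s}
\Db(S)\approx h*\cB_o.
\end{equation}

Choose $d$ as in Lemma~\ref{lemma:tail} and then $j$, both so large that~\eqref{eq:hurwitz} holds. Let $X_N$ be the corresponding blowup, and put
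\begin{equation*}
\cB'={}^\perp\langle L_0,\dots,L_r\rangle\subset\Db(X_N).
\end{equation*}
We describe this framed category in two ways. First, Lemma~\ref{lemma:tail} shows that $\cB'=([d],b^j)*\cC$ for some framed category $\cC$. Second, we have $\Db(X_N)=(b^N,\ell)*\cB_o$ by Lemma~\ref{lemma:surface}. Mutating the first $N$ objects to the right of the $L_i$ and using~\eqref{eq:pass}, we find that $\cB'=c^N*\cB_o$, where $c=\tau_\ell^{-1}(b)$.

Now Proposition~\ref{prop:words} yields
\begin{align*}
\Db(X_N)&=(\ell,[d],b^j)*\cC\\
&\approx(b^r,h,[d],b^j)*\cC&&\text{by~\eqref{eq:hurwitz}}\\
&\approx(b^r,h,c^N)*\cB_o&&\text{as both are }(b^r,h)*\cB'\\
&\approx(b^N,b^r,h)*\cB_o&&\text{by~\eqref{eq:pass} and~\eqref{eq:product}}\\
&\approx b^{N+r}*\Db(S)&&\text{by~\eqref{eq:s}.}
\end{align*}
The last category is $\Db(S_{N+r})$ by Lemma~\ref{lemma:surface}.
\end{proof}

\section{Application to Severi's question}

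To prove Theorem~\ref{thm:intro} it is enough to show that $Y$ is stably equivalent to $\PP^2$. The number of points is then determined, because $\approx$ preserves the rank of $\rN$ and $b_2(Y)=10-K_Y^2$.

\subsection{Elliptic surfaces}

A Wahl singularity appears when a multiple fiber collides with a nodal one. Degenerations of this kind were studied by Kawamata \cite{Kaw92}. We include the construction we need.

\begin{lemma}\label{lemma:log}
Let $Y\to\PP^1$ be a relatively minimal elliptic surface with a reduced irreducible nodal fiber, and let $m\ge2$. There is a Wahl degeneration whose central fiber is bimeromorphic to $Y$, and whose smooth fibers are obtained from $Y$ by a logarithmic transformation of multiplicity $m$ at a smooth fiber.
\end{lemma}

\begin{proof}
A neighborhood $U$ of the nodal fiber is isomorphic to the Tate family $q\colon U\to D$ over a disc, with fibers $\CC^*/q^\ZZ$ for $q\ne0$, see \cite[Chapter~V]{BHPV}. The group $\CC^*$ acts on $U$ by translations. Near the node there are coordinates $x$, $y$ of weights $1$, $-1$ such that $q=xy$. Let $D'\subset D$ be a smaller disc, and consider
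\begin{equation*}
V=\{(u,z,t)\in U\times\CC\times D'\mid q(u)=z^m+t\}
\end{equation*}
with the action $\zeta\cdot(u,z,t)=(\zeta u,\zeta z,t)$ of $\mu_m$. The map $(u,z,t)\mapsto(z^{-1}u,t)$ identifies $(V\setminus\{z=0\})/\mu_m$ with the complement of the divisor $\{q=t\}$ in $U\times D'$. Use it to glue $V/\mu_m$ to the complement of this divisor in $Y\times D'$. The result is a proper flat family $\cW\to D'$.

The space $V$ is smooth, and $\mu_m$ acts freely away from the point $x=y=z=0$. Hence $\cW$ is $\QQ$-Gorenstein. For $t\ne0$ the surface $\cW_t$ is smooth. It agrees with $Y$ away from the fiber $q=t$, which is replaced by a smooth fiber of multiplicity $m$. The surface $\cW_0$ has just one singular point,
\begin{equation*}
\{xy=z^m\}\big/\tfrac1m(1,-1,1)\ \cong\ \tfrac1{m^2}(1,m-1).
\end{equation*}
Finally, for $t=0$ the gluing map is induced by translation by the inverse of the section $u=z$ of the family $q=z^m$. This section extends over $z=0$ by $x=z$, $y=z^{m-1}$. So the translation is bimeromorphic, and $\cW_0$ is bimeromorphic to $Y$.
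\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:intro}(a)}]
By Lemma~\ref{lemma:classical} we may assume that $Y$ is minimal and not rational. Since $p_g(Y)=q(Y)=0$, the classification of surfaces shows that $Y$ is a relatively minimal elliptic surface over $\PP^1$ with Euler number $12$. Let $m_1,\dots,m_s$ be the multiplicities of its multiple fibers.

Let $Y^{(0)}$ be a rational elliptic surface with a section and a nodal fiber. For $1\le i\le s$ let $Y^{(i)}$ be a smooth fiber of the degeneration of Lemma~\ref{lemma:log}, applied to $Y^{(i-1)}$ with $m=m_i$; it again has a nodal fiber. Relatively minimal elliptic surfaces over $\PP^1$ with the same positive Euler number and the same multiplicities are deformation equivalent \cite[Chapter~I, \S7]{FM}. Hence $Y^{(s)}$ satisfies~\eqref{eq:severi} and is stably equivalent to $Y$.

By Theorem~\ref{thm:main} and Lemma~\ref{lemma:classical}, if $Y^{(i)}$ satisfies~\eqref{eq:severi}, then $Y^{(i-1)}$ does too, and they are stably equivalent. By descending induction, $Y$ is stably equivalent to the rational surface $Y^{(0)}$, and hence to $\PP^2$.
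\end{proof}

\subsection{Surfaces of general type}

When there are several singular points, we smooth them one at a time.

\begin{proof}[Proof of Theorem~\textup{\ref{thm:intro}(b)}]
Let $p_1,\dots,p_s$ be the singular points of $W$. Each has a smooth one-dimensional $\QQ$-Gorenstein deformation space. Since $H^2(W,T_W)=0$, the base of the versal $\QQ$-Gorenstein deformation of $W$ maps smoothly to the product of these spaces, see \cite[\S3]{Hac04} and \cite[\S2]{LP}. We may take this base to be a polydisc with coordinates including $t_1,\dots,t_s$, so that $p_i$ is smoothed where $t_i\ne0$ and deforms trivially along $t_i=0$. The locus $t_1\cdots t_s\ne0$ is connected, so the fibers over it are deformation equivalent to $Y$.

Fix a small $\varepsilon\ne0$. For $0\le i\le s$ let $Y^{(i)}$ be the minimal resolution of the fiber over the point where $t_1=\dots=t_i=\varepsilon$ and all other coordinates vanish. Thus $Y^{(0)}$ is rational, and $Y^{(s)}$ is deformation equivalent to $Y$.

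For $1\le i\le s$, let $t_i$ vary while the other coordinates stay as for $Y^{(i)}$, and simultaneously resolve the singularities $p_{i+1},\dots,p_s$, which deform trivially. This gives a Wahl degeneration with a smooth fiber $Y^{(i)}$, whose central fiber has minimal resolution $Y^{(i-1)}$. Theorem~\ref{thm:main} and descending induction show that all $Y^{(i)}$ satisfy~\eqref{eq:severi} and are stably equivalent. We conclude by Lemma~\ref{lemma:classical}.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:intro}}]
Lee and Park \cite{LP} construct a simply connected surface of general type with $p_g=0$ and $K^2=2$. It is a $\QQ$-Gorenstein smoothing of a rational surface $W$ with five Wahl singularities and $H^2(W,T_W)=0$. Apply Theorem~\ref{thm:intro}(b) to it, and Theorem~\ref{thm:intro}(a) to the surfaces $E(2,3)$ and $E(2,3,7)$ of Example~\ref{ex:dolgachev}. Blowing up these three surfaces and $\PP^2$ until they have the same sufficiently large Picard number gives the required four surfaces.
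\end{proof}

\begin{thebibliography}{BHPV04}

\bibitem[Art62]{Art}
M.~Artin. Some numerical criteria for contractability of curves on algebraic surfaces. {\em Amer. J. Math.}, 84:485--496, 1962.

\bibitem[BHPV04]{BHPV}
W.~Barth, K.~Hulek, C.~Peters, and A.~Van de Ven. {\em Compact complex surfaces}. Springer, second edition, 2004.

\bibitem[CL18]{CL}
Y.~Cho and Y.~Lee. Exceptional collections on Dolgachev surfaces associated with degenerations. {\em Adv. Math.}, 324:394--436, 2018.

\bibitem[Dol66]{Dol}
I.~Dolgachev. On Severi's conjecture on simply connected algebraic surfaces. {\em Dokl. Akad. Nauk SSSR}, 170, 1966.

\bibitem[FM94]{FM}
R.~Friedman and J.~Morgan. {\em Smooth four-manifolds and complex surfaces}. Springer, 1994.

\bibitem[Hac04]{Hac04}
P.~Hacking. Compact moduli of plane curves. {\em Duke Math. J.}, 124:213--257, 2004.

\bibitem[Hac13]{Hac13}
P.~Hacking. Exceptional bundles associated to degenerations of surfaces. {\em Duke Math. J.}, 162:1171--1202, 2013.

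\bibitem[HT20]{HT}
A.~Harder and A.~Thompson. Pseudolattices, del Pezzo surfaces, and Lefschetz fibrations. {\em Trans. Amer. Math. Soc.}, 373, 2020.

\bibitem[HTU17]{HTU}
P.~Hacking, J.~Tevelev, and G.~Urz\'ua. Flipping surfaces. {\em J. Algebraic Geom.}, 26:279--345, 2017.

\bibitem[Iit70]{Iit}
S.~Iitaka. Deformations of compact complex surfaces, II. {\em J. Math. Soc. Japan}, 22:247--261, 1970.

\bibitem[Kaw92]{Kaw92}
Y.~Kawamata. Moderate degenerations of algebraic surfaces. In {\em Complex algebraic varieties (Bayreuth, 1990)}, Lecture Notes in Math. 1507. Springer, 1992.

\bibitem[Kaw21]{Kaw21}
Y.~Kawamata. Semi-orthogonal decomposition and smoothing. arXiv:2112.14452.

\bibitem[KKS22]{KKS}
J.~Karmazyn, A.~Kuznetsov, and E.~Shinder. Derived categories of singular surfaces. {\em J. Eur. Math. Soc.}, 24:461--526, 2022.

\bibitem[KS25]{KS}
A.~Kuznetsov and E.~Shinder. Derived categories of Fano threefolds and degenerations. {\em Invent. Math.}, 239, 2025.

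\bibitem[KSB88]{KSB}
J.~Koll\'ar and N.~Shepherd-Barron. Threefolds and deformations of surface singularities. {\em Invent. Math.}, 91:299--338, 1988.

\bibitem[Kuz17]{Kuz17}
A.~Kuznetsov. Exceptional collections in surface-like categories. {\em Mat. Sb.}, 208(9), 2017.

\bibitem[Kuz22]{Kuz22}
A.~Kuznetsov. Simultaneous categorical resolutions. {\em Math. Z.}, 300:3551--3576, 2022.

\bibitem[LP07]{LP}
Y.~Lee and J.~Park. A simply connected surface of general type with $p_g=0$ and $K^2=2$. {\em Invent. Math.}, 170:483--505, 2007.

\bibitem[Mat20]{Mat}
A.~Mathew. Kaledin's degeneration theorem and topological Hochschild homology. {\em Geom. Topol.}, 24:2675--2708, 2020.

\bibitem[Orl92]{Orl92}
D.~Orlov. Projective bundles, monoidal transformations, and derived categories of coherent sheaves. {\em Izv. Ross. Akad. Nauk Ser. Mat.}, 56:852--862, 1992.

\bibitem[Orl03]{Orl03}
D.~Orlov. Derived categories of coherent sheaves and equivalences between them. {\em Russian Math. Surveys}, 58:511--591, 2003.

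\bibitem[Orl16]{Orl16}
D.~Orlov. Smooth and proper noncommutative schemes and gluing of DG categories. {\em Adv. Math.}, 302:59--105, 2016.

\bibitem[Per19]{Per}
A.~Perry. Noncommutative homological projective duality. {\em Adv. Math.}, 350:877--972, 2019.

\bibitem[PPS09a]{PPS3}
H.~Park, J.~Park, and D.~Shin. A simply connected surface of general type with $p_g=0$ and $K^2=3$. {\em Geom. Topol.}, 13:743--767, 2009.

\bibitem[PPS09b]{PPS4}
H.~Park, J.~Park, and D.~Shin. A simply connected surface of general type with $p_g=0$ and $K^2=4$. {\em Geom. Topol.}, 13:1483--1494, 2009.

\bibitem[TU22]{TU}
J.~Tevelev and G.~Urz\'ua. Categorical aspects of the Koll\'ar--Shepherd-Barron correspondence. arXiv:2204.13225.

\bibitem[Wah81]{Wah}
J.~Wahl. Smoothings of normal surface singularities. {\em Topology}, 20:219--246, 1981.

\end{thebibliography}

\end{document}
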